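\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\O}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\m}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\tX}{\tilde X}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\title{\bf Topology and $\C^*$-Symmetry of Surface Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}
A normal surface singularity has an infinite reductive group of symmetries
exactly if it is weighted homogeneous (Scheja, Wiebe). M\"uller \cite{Mu}
has shown how the symmetries are then reflected in the central curve of the
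resolution and in the homology of the link. But topology cannot see the
$\C^*$ itself. If terms of higher weighted degree are added to a weighted
homogeneous polynomial with an isolated critical point, the resulting
semi-weighted homogeneous germ has the same embedded topological type and,
as a rule, no $\C^*$-action. One would like to know whether this is the only
way to lose the symmetry while keeping the topology. Varchenko \cite{V} has
shown this for small $\mu$-constant deformations. Saeki \cite{Sae} and Xu and
Yau \cite{XY} have shown that two weighted homogeneous isolated singularities
in $\C^3$ of the same topological type have the same weights. Neither result
applies to an arbitrary germ which merely has the topological type of a
weighted homogeneous one. For such a germ even Zariski's question, whether the
multiplicities agree, seems to have remained open; see \cite{Sam} for recent
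partial results. Two preprints of OpenAI \cite{O1} give counterexamples to
Zariski's question in $\C^4$ and, in high dimension, among weighted
homogeneous polynomials. They leave the case of surfaces open.

We prove that an isolated singularity in $\C^3$ with the embedded topological
type of a weighted homogeneous one is semi-weighted homogeneous, with the same
weights. It is enough that the fundamental groups of the links are isomorphic
and that the complex monodromy operators are conjugate. Thus a topological
type which has a member with $\C^*$-action consists of a single
$\mu$-constant family. In particular, Zariski's question has an affirmative
answer in $\C^3$ as soon as one of the two germs is a weighted homogeneous
isolated singularity. Moreover, the reductive symmetries of any germ of such a
type are linear symmetries of its principal part.

If the central curve is rational we use the filtration of Tomari and Watanabe
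\cite{TW}. If it has positive genus the resolution graph no longer determines
the graded ring, and we work in the ambient space. The log canonical model of
Odaka and Xu \cite{OX} provides a valuation on $\C^3$ which extends that of
the central curve. The Seifert form and the eigenvalues of the monodromy
determine its value on the defining equation. The zeta function of the
monodromy then gives a lower bound for its log discrepancy, and the link says
that this bound is attained. This forces the valuation to be monomial. Log
minimal models and their index one covers have recently been applied to
$\mu$-constant families of surfaces in \cite{O2}; we do not use the results of
that paper.

\section{The central curve}
Throughout, $f$ is a weighted homogeneous polynomial in three variables with
an isolated critical point at $0$. Its degree is $d$, and its weights are
positive integers without common divisor, normalized as usual by
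$w_1\le w_2\le w_3\le d/2$. We put $X_f=\{f=0\}$ and
\[ b=\frac{d}{w_1w_2w_3},\qquad \ep=d-w_1-w_2-w_3 . \]
Let $g\in\C\{x,y,z\}$, $g(0)=0$, be any germ with an isolated critical point.
We write $X$ for its zero set, $L$ for the link, $F$ for the Milnor fibre,
$h$ for the monodromy operator on $H_2(F,\Z)$ and $\mu$ for the Milnor number.

\begin{theorem}\label{main}
The following conditions are equivalent.
\begin{itemize}
\item[\rm(i)] The germs of pairs $(\C^3,X)$ and $(\C^3,X_f)$ are homeomorphic.
\item[\rm(ii)] The links of $X$ and $X_f$ have isomorphic fundamental groups,
and the monodromy operators of $g$ and $f$ are conjugate over $\C$.
\item[\rm(iii)] In suitable coordinates, with weights $w_1,w_2,w_3$, one has
\[ g=g_d+\text{terms of degree}>d, \]
where $g_d$ is weighted homogeneous of degree $d$ with an isolated critical
point.
\end{itemize}
\end{theorem}

That (i) implies (ii) is due to L\^e \cite{Le}. If (iii) holds then $g$ is
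joined to $g_d$, and $g_d$ to $f$, by finitely many $\mu$-constant families
which are linear in the parameter. These are topologically trivial \cite{P},
whence (i). The proof that (ii) implies (iii) will be completed in section 5.
Until then we assume (ii). In particular $h^d=1$ and
$\mu=\prod(d/w_i-1)$.

If $\ep<0$ then $X_f$ is a rational double point. Among hypersurfaces these
are characterized by the finiteness of the local fundamental group, and they
are determined by this group \cite{Du}. Hence $X\simeq X_f$. If $\ep\ge0$ then
$X$ and $X_f$ have the same minimal good resolution graph, since the local
fundamental group determines the graph except for cyclic quotient and cusp
singularities \cite{N}. For $\ep=0$ both singularities are simple elliptic of
the same degree, and (iii) follows from \cite{Sai}. From now on let $\ep>0$.

The graph is star shaped \cite{OW}. Contracting its branches in the resolution
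of $X$ we obtain a modification $X'\to X$ whose exceptional set is the smooth
central curve $C$. At $p\in C$ the surface $X'$ has a cyclic quotient
singularity, of order $\alpha_p\ge1$ say, and the pair $(X',C)$ is purely log
terminal (plt). For $X_f$ this modification is the weighted blowing up. As the
graphs agree we have
\begin{equation}\label{graph}
C\cdot C=-b,\qquad K_{X'}+C=-\ep C,
\end{equation}
where $K_{X'}$ is the divisor of a generator of $\omega_X$.

\begin{proposition}\label{rational}
If $C$ is rational then {\rm(iii)} holds.
\end{proposition}
\begin{proof}
Let $\F_j=H^0(X',\O(-jC))\subseteq\O_X$. These ideals define the
$\m_X$-adic topology. By \cite[\S6]{TW} the ring
$\gr\O_X=\bigoplus\F_j/\F_{j+1}$ is a subring of the normal graded domain
\[ R=\bigoplus_{j\ge0}H^0\bigl(C,\O(-jC)/\O(-(j+1)C)\bigr), \]
and the degrees of the line bundles occurring here depend only on the graph.
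For $X_f$ both rings are the affine coordinate ring. Since $C$ is rational,
$R$ has the Hilbert series $(1-t^d)/\prod(1-t^{w_i})$.

By (\ref{graph}) and the Kawamata--Viehweg vanishing theorem,
$H^1(X',\O(-(j+1)C))=0$ for $j\ge\ep$. So $\gr\O_X$ and $R$ agree in these
degrees. As $X'$ has rational singularities, (\ref{graph}) also gives
$p_g(X)=\dim\O_X/\F_{\ep+1}$. By Laufer's formula \cite{Lau} the number
$\mu-12p_g$ depends only on the graph. Hence
$p_g(X)=p_g(X_f)=\sum_{j\le\ep}\dim R_j$, and $\gr\O_X=R$.

Choose minimal homogeneous generators $y_i$ of $R$ and lifts
$\tilde y_i\in\O_X$. No relation among the $y_i$ has a linear term. Let $e$ be
the least degree of a relation. The $\tilde y_i$ with $\deg y_i\le e$ are
linearly independent in $\m_X/\m_X^2$. Otherwise there would be a non-zero
linear form $l$ in these variables and a polynomial $Q$ of order $\ge2$ with
$(l-Q)(\tilde y)\in\F_{e+1}$. The part of lowest weighted degree of $l-Q$
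would be a relation. It would have degree $e$ and therefore contain $l$, which
is impossible. Thus there are at most three generators of degree $\le e$.

Any two generators are algebraically independent. For an irreducible relation
between two of them has the form $y_1^p=cy_2^q$ with coprime $p,q\ge2$, and by
normality $y_1$ would be a $q$-th power. Hence a relation $f_0$ of degree $e$
involves three generators $y_1,y_2,y_3$. They have degree $<e$, and there is
no other generator of degree $\le e$. If there are $s$ independent relations
of degree $e$, the Hilbert series of $R$ is congruent to
$(1-t^e)^s/\prod_{i\le3}(1-t^{\deg y_i})$ modulo $t^{e+1}$. It follows that
$e=d$ and that the degrees of $y_1,y_2,y_3$ are the $w_i$.

The polynomial $f_0$ is irreducible. So $\C[y_1,y_2,y_3]/(f_0)$ embeds into
$R$, and comparison of Hilbert series shows equality. Since $R$ is normal,
$f_0$ has an isolated critical point. The $\tilde y_i$ extend to coordinates
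on $(\C^3,0)$ whose weight filtration induces the filtration $\F_j$.
Consequently $f_0$ is, up to a constant, the initial form of $g$.
\end{proof}

\section{A divisor through the central curve}
By finite determinacy we may assume that $g$ is a polynomial. Let $U$ be an
affine neighbourhood of $0$ in which $X$ has no other singular point. By
\cite[Theorem 1.1]{OX} the pair $(U,X)$ has a log canonical model. This is a
projective birational morphism $\pi:Y\to U$, with $Y$ normal, such that
$(Y,\tX+E)$ is log canonical (lc) and $K_Y+\tX+E$ is $\pi$-ample. Here $\tX$
is the strict transform of $X$ and $E=\sum E_i$ is the reduced exceptional
divisor. Such a model is unique. It is an isomorphism over $U-0$, and
$\pi^{-1}(0)=E$ because $U$ is smooth and $X$ is not lc. Write
\[ \operatorname{div}g=\tX+M,\qquad M=\sum m_iE_i,\qquad
   K_Y=\sum(A_i-1)E_i . \]
The group of $n$-th roots of unity is denoted by $\Z_n$.

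\begin{lemma}\label{chart}
One has $\tX=X'$ and $\tX\cap E=C$. Exactly one component of $E$, say $E_0$,
meets $\tX$; put $m=m_0$. Near any $p\in C$ the space $Y$ is a quotient
$\C^3/\Z_n$ by a diagonal action which is free in codimension one and faithful
on $z_1$. In this chart $E_0=\{z_1=0\}$, $\tX=\{z_2=0\}$ and
\[ g=z_1^mz_2,\qquad dx\wedge dy\wedge dz=
   \text{\rm unit}\cdot z_1^{A_0-1}dz_1\wedge dz_2\wedge dz_3 . \]
If $r$ is the value of $n$ at a general point of $C$ then $n=r\alpha_p$, the
numbers $r$ and $m$ are coprime, and $E_0|_{\tX}=C/r$.
\end{lemma}
\begin{proof}
At the generic point of a curve in $\tX\cap E$ the boundary has at least two
branches. By the classification of lc surface pairs \cite[Theorem 4.15]{KM}
it has exactly two, and the curve has coefficient $1$ in the different on the
normalization of $\tX$. By adjunction this normalization is therefore the log
canonical model of $X$, which by (\ref{graph}) is $X'$. Hence $\tX\cap E$ is
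the image of $C$ and is contained in a single component $E_0$.

Let $p$ be a point of this curve and $D$ a general Cartier divisor through
$p$. As $(X',C)$ is plt it stays lc if a small multiple of $D$ is added. By
inversion of adjunction \cite{Ka} the same holds for $(Y,\tX+E)$ near $p$. So
$p$ is not an lc centre. Since intersections of lc centres are unions of lc
centres \cite[Theorem 7.8]{Ko}, no $E_i$ with $i\ne0$ meets $\tX$. Near $\tX$
we now have $K_Y+\tX+E\sim(A_0-m)E_0$. This divisor is $\Q$-Cartier, and
$A_0\ne m$ by ampleness. Thus $E_0$ and $\tX$ are $\Q$-Cartier there.

Let $\hat Y\to(Y,p)$ be the index one cover of $E_0$, with group $\Z_n$. The
preimage $\hat E$ of $E_0$ is defined by a function $z_1$ on which $\Z_n$ acts
by a faithful character. The preimage $\hat X$ of $\tX$ is defined by
$z_2=g/z_1^m$. The pair $(\hat Y,\hat X+\hat E)$ is lc, even after adding a
small multiple of $D$. As $\hat E$ is Cartier and everything is smooth outside
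$\hat E$, the pair $(\hat Y,\hat X)$ is plt. So $\hat X$ is normal
\cite[Proposition 5.51]{KM}. By adjunction $(\hat X,\hat E|_{\hat X})$ is lc
with no zero dimensional lc centre. Hence the Cartier divisor
$\hat E|_{\hat X}$ is a smooth curve. It follows that $\hat X$ and $\hat Y$
are smooth and that $z_1,z_2$ can be completed to coordinates by a
semi-invariant $z_3$. In particular $\tX=\hat X/\Z_n$ is normal.

Finally, $\Z_r$ is the kernel of the action on $z_3$. It acts on $\hat X$ by
reflections, and $\Z_n/\Z_r$ acts freely on $\hat X/\Z_r$ outside the origin.
It acts faithfully on $z_2$ because the cover is unramified in codimension
one. This gives the last assertions.
\end{proof}

For a divisorial valuation $u=c\cdot\ord_D$ over a smooth germ we denote by
$A(u)$ its log discrepancy, that is, $c$ times one plus the order of the volume
form along $D$. Put
\[ v=\frac1r\ord_{E_0},\qquad \delta=v(g)=\frac mr . \]
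Intersecting $\tX\sim-mE_0$ and $K_Y+\tX+E\sim(A_0-m)E_0$ with $C$ and using
(\ref{graph}) we find
\begin{equation}\label{numbers}
\tX\cdot C=\delta b,\qquad A(v)=\delta-\ep .
\end{equation}
For $f$ the model $Y$ is the weighted blowing up, $v$ is the weighted order and
$\delta=d$. In general we have to allow for further components $E_i$, and
$E_0$ may be very singular away from $C$.

\begin{lemma}\label{ideal}
For sufficiently divisible $k$ there is an ideal $I$ with zero set $0$ such
that $I\O_Y=\O(-kM)$. The morphism $\rho$ from $Y$ to the normalized blowing
up of $I$ is an isomorphism near $\tX$ and contracts all $E_i$ with $i\ne0$.
Thus $v$ is the only Rees valuation of $I$. The multiplicities of $I$ and of
its restriction to a smooth surface $H=\{x=0\}$ are
\[ e(I)=k^3\delta^2b,\qquad e(I|_H)=k^2\delta b\cdot v(x). \]
\end{lemma}
\begin{proof}
By (\ref{numbers}) a complete curve in $Y$ has positive intersection with
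$\tX$ unless it is disjoint from $\tX$. We use an argument of Zariski. Let $D$
be a Cartier multiple of $\tX$. Then $\O_D(D)$ is relatively ample. So for
large $j$ the maps $H^1(Y,\O((j-1)D))\to H^1(Y,\O(jD))$ of finite dimensional
spaces are surjective, hence eventually bijective. Then all sections of
$\O_D(jD)$ lift, and $\O(jD)$ is globally generated. As $k\tX\sim-kM$ we may
take $I=\pi_*\O(-kM)$. The curves contracted by $\rho$ are the complete curves
disjoint from $\tX$, which gives the assertion on $\rho$. Finally
$\tX^2\cdot E_0=\delta b/r$ and $\tX^2\cdot E_i=0$ for $i\ne0$. The two
multiplicities are $\sum km_i\,(k\tX)^2\cdot E_i$ and
$\sum\ord_{E_i}(x)\,(k\tX)^2\cdot E_i$.
\end{proof}

We fix such a $k$, divisible by $w_1w_2w_3$.

\section{The degree}
\begin{proposition}\label{degree}
If $C$ has positive genus then $\delta=d$.
\end{proposition}

This follows from the next three Lemmas. The first shows $\delta>d/2$, and the
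other two show that $d/\delta$ is an integer.

\begin{lemma}\label{half}
One has $\delta>d/2$.
\end{lemma}
\begin{proof}
Let $j(g)$ be the Jacobian ideal. Away from $\tX$ the ideal $I\O_Y$ is
generated by $g^k$, and $g$ is integral over $j(g)$. In a chart of Lemma
\ref{chart} it is generated by $z_1^{km}$, and
$z_1^m=\partial g/\partial z_2$ lies in the ideal generated by $j(g)$. So $I$
is integral over $j(g)^k$. Hence $k^3\mu\le e(I)$, that is,
$\mu\le\delta^2b$. On the other hand $1-t\ge4^{-t}$ for $0\le t\le1/2$. Since
$\sum w_i<d$ this yields $\mu=d^2b\prod(1-w_i/d)>d^2b/4$.
\end{proof}

Let $E_0^\circ$ be the set of points of $E_0-\tX$ where $Y$ and $E$ are
smooth. Let $S\to E_0$ be a resolution such that $S-E_0^\circ$ is a divisor
$\bigcup D_j$ with simple normal crossings. We regard $C$ as a curve on $S$.

\begin{lemma}\label{linking}
If $H_1(C,\Q)\to H_1(S,\Q)$ is not injective then $d/\delta$ is an integer.
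\end{lemma}
\begin{proof}
For a loop $c$ on $C$ in general position let $T_c$ be the torus in $L$ formed
by the Seifert fibres over $c$. The map $c\mapsto T_c$ identifies $H_1(C,\Z)$
with $H_2(L,\Z)$, which is the kernel of $h-1$ on $H_2(F,\Z)$. Let $\theta$ be
the Seifert form. Choose a primitive class $c$ which vanishes in $H_1(S,\Q)$.
We claim that
\begin{equation}\label{seifert}
\theta(T_c,T_{c'})=\pm\,\delta\;c\cdot c'\qquad\text{for all }c'\in H_1(C,\Z).
\end{equation}

Let $B$ be a Milnor ball. For a $2$-cycle $T$ in $B-X$ let $\ell(T)$ be its
linking number with $T_{c'}$. This is the intersection number of a chain in
$B-0$ bounding $T$ with the cone over $T_{c'}$ in $X-0$. Near $E$ we let this
cone consist of the punctured normal discs of $C$ in $\tX$ along $c'$. Small
normal circles of $E_0$ define a tube map $\tau:H_1(E_0^\circ)\to H_2(B-X)$.

We first show that $\ell\circ\tau$ vanishes on the kernel of
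$H_1(E_0^\circ,\Q)\to H_1(S,\Q)$. This kernel is spanned by the meridians
$\gamma_j$ of the $D_j$, and $\sum_j(D_i\cdot D_j)\gamma_j=0$ for every $i$.
The $D_i$ whose image in $E_0$ misses $C$ are orthogonal to $\tX|_S$, which
has positive square. So their intersection matrix is negative definite, and
the kernel is spanned by the remaining $\gamma_j$. Each of these can be placed
in a small chart $V$ around a point of $C$ not on $c'$. Now $V-E$ is a finite
quotient of a space homotopy equivalent to a circle, so $H_2(V-E,\Q)=0$. As
$V$ misses the cone over $T_{c'}$ we obtain $\ell(\tau\gamma_j)=0$.

Along $c$ the tori $\{|z_1|=|z_2|=\text{const}\}/\Z_r$ form a trivial bundle.
Let $\sigma_1,\sigma_2$ be the $z_1$-circle and the $z_2$-circle in the fibre.
On them $\arg g$ has degree $m$ and $1$, respectively. Lift $c$ to a loop
$\tilde c$ in this bundle on which $\arg g$ has degree $0$. The torus
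$\tilde c\times(\sigma_1-m\sigma_2)$ projects onto $rT_c$, and $\arg g$ is null
homotopic on it. So it represents $r$ times the push-off of $T_c$ into a Milnor
fibre. The torus $\tilde c\times\sigma_1$ is the tube over a loop homotopic to
$c$ in $S$, whence $\ell(\tilde c\times\sigma_1)=0$. And $\sigma_2$ is a
meridian of $X$, whence $\ell(\tilde c\times\sigma_2)=\pm\,c\cdot c'$. This
proves (\ref{seifert}).

The form $\theta$ is unimodular and $\ker(h-1)$ is a primitive sublattice. So
there is $\xi\in H_2(F,\Z)$ with $\theta(\xi,T_{c'})=c\cdot c'$ for all $c'$.
As $h^d=1$, the class $\xi'=\xi+h\xi+\ldots+h^{d-1}\xi$ lies in $H_2(L,\Z)$.
As $h$ preserves $\theta$ we have $\theta(\xi',T_{c'})=d\;c\cdot c'$. Since
$h$ is semisimple, $\theta$ is non-degenerate on $\ker(h-1)$. Therefore
$\xi'=\pm(d/\delta)\,T_c$. But $T_c$ is primitive.
\end{proof}

\begin{lemma}\label{irregular}
If $H_1(S,\Q)\ne0$ then a primitive $m$-th root of unity is an eigenvalue of
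$h$. Hence $m$ divides $d$, and $d/\delta$ is an integer.
\end{lemma}
\begin{proof}
An exceptional divisor over a smooth point is ruled \cite{Ab}. So $S$ maps
onto a curve $\Gamma$ of positive genus with general fibre
$\Phi\simeq\mathbb P^1$. The part of the Milnor fibre near $E_0^\circ$ is an
unramified $\Z_m$-cover $Z^\circ\to E_0^\circ$, on which the monodromy acts as
a generator of the covering group \cite{AC2}. In a chart of Lemma \ref{chart}
the cover is $\{z_1^mz_2=1\}/\Z_n$. With $t=1/z_1$ it extends over $C$ as the
quotient of the $(t,z_3)$-plane by $\Z_n$. Thus it is totally ramified along
$C$ and has only quotient singularities there. Let $Z$ be an equivariant good
resolution of the normalization of $E_0$ in $Z^\circ$, and let
$\beta:Z\to\Gamma$ be the induced map.

We claim that the cover has at least three branch points on $\Phi$. This is
clear if $C\cdot\Phi\ge3$. If $C\cdot\Phi=2$, the two points of $C\cap\Phi$
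have the same local monodromy, of order $m$. Now $d\ge4$, so $m\ge3$ by Lemma
\ref{half}, and there must be a third branch point. As $\tX|_S$ is big, the
only other case is $C\cdot\Phi=1$. Write
\[ (K_Y+\tX+E)|_S=K_S+C+\Delta . \]
Ampleness gives $\Delta\cdot\Phi>1$. Consider
$\Theta=(A_0/m)M-\sum A_iE_i$. It is $\rho$-exceptional, and on the curves
contracted by $\rho$ the divisor $-\Theta$ is numerically equivalent to
$K_Y+\tX+E$. By the negativity lemma \cite[Lemma 3.39]{KM} it is effective.
Hence
\[ (K_S+C+\Delta)\cdot\Phi=(1-A_0/m)\,\tX\cdot\Phi-\Theta\cdot\Phi
   <\tX\cdot\Phi=1/r . \]
So $1<\Delta\cdot\Phi<2$, and some component of $\Delta$ dominating $\Gamma$
has a non-integral coefficient. It is not exceptional over the normalization
of $E_0$, since a non-rational exceptional curve over an lc surface pair has
coefficient $1$. Thus its coefficient is $1-1/n$ with $n\ge2$, and
transversally to it $Y$ is a cyclic quotient $\C^2/\Z_n$ with $g=z_1^m$. The
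cover has ramification index $n$ along this curve. On the image of the
$z_1$-axis $g$ has order $m/n$, and this is at least $2$ because $g$ is
singular. So we have found a branch point which is not totally ramified. A
cyclic cover of $\mathbb P^1$ with only two branch points is totally ramified
at both. The claim follows.

For a faithful character of $\Z_m$, the corresponding part of the first
cohomology of a general fibre of $\beta$ has dimension equal to the number of
branch points minus two. Hence there is a faithful character $\lambda$ such
that the eigensheaf $\mathcal V=(\beta_*\omega_Z)_\lambda$ is not zero. We show
that it has a section, by a generic vanishing argument as in \cite{CH}.

The pullback of $\tX$ to $Z$ is nef and big. Its support $D$ consists of a copy
of $C$, fixed pointwise by $\Z_m$, with trees of rational curves attached. For
$P\in\Pic^0\Gamma$ the Kawamata--Viehweg theorem gives
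$H^1(Z,\beta^*P(-D))=0$. So $H^1(Z,\beta^*P)$ embeds into
$H^1(D,\beta^*P)=H^1(C,\beta^*P)$, and $\Z_m$ acts trivially on it. By Serre
duality and the Leray sequence, $H^1(\Gamma,\mathcal V\otimes P)=0$ for all
$P$. If $\mathcal V$ had no section then $\chi(\mathcal V)=0$, and all
cohomology groups of all $\mathcal V\otimes P$ would vanish. Regarded as a
sheaf on the Jacobian, $\mathcal V$ would have Fourier transform zero. By
\cite{Muk} this contradicts $\mathcal V\ne0$.

Thus $\lambda$ occurs in $H^{2,0}(Z)$, which embeds into the image of
$H^2_c(Z^\circ)\to H^2(Z^\circ)$. This map factors equivariantly through
$H^2(F)$, and the Lemma is proved.
\end{proof}

\section{The weights}
In this section $C$ has positive genus. By Proposition \ref{degree} and
(\ref{numbers}),
\begin{equation}\label{known}
v(g)=d,\qquad v(I)=kd,\qquad A(v)=w_1+w_2+w_3 .
\end{equation}
We have to show that $v$ is monomial.

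We write zeta functions additively. For a function $\varphi$ vanishing at a
point $p$ of a complex space put $\zeta_p(\varphi)=\sum c_N[N]$ if the
alternating product of the polynomials $\det(1-t\cdot\text{monodromy})$ on the
cohomology of the Milnor fibre is $\prod(1-t^N)^{c_N}$. Passing to $\varphi^k$
replaces $[N]$ by $[kN]$. If $\sigma$ is a proper modification which is an
isomorphism outside the zero set of $\varphi$, then $\zeta_p(\varphi)$ is the
integral of $\zeta_q(\varphi\circ\sigma)$ over $q\in\sigma^{-1}(p)$ with
respect to the Euler characteristic, see \cite{AC2} and \cite[\S6.1]{Di}.

For an $\m$-primary ideal $J\subseteq\C\{x,y,z\}$ choose a modification which
is an isomorphism outside $0$ and makes $J$ invertible. Define $\zeta(J)$ as
the integral, over the fibre of $0$, of the zeta functions of local generators
of $J$; compare \cite{VV}. By the preceding formula it does not depend on the
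modification. On a log resolution it equals
$\sum_D\chi(D^\circ)[\ord_DJ]$, where $D$ runs over the exceptional divisors
and $D^\circ$ is the part of $D$ lying on no other.

\begin{lemma}\label{zeta}
$\zeta(I)=[kd/w_1]+[kd/w_2]+[kd/w_3]$.
\end{lemma}
\begin{proof}
We compute on $Y$. Outside $C$ the ideal $I$ is generated along $E$ by $g^k$.
At $p\in C$ the Milnor fibre of $g=z_1^mz_2$ has the rational homology of a
circle and trivial monodromy, so $\zeta_p(g^k)=0$. The generator $z_1^{km}$ of
$I$ has the zeta function $[km/n]=[kd/\alpha_p]$. Hence
\[ \zeta(I)=\zeta_0(g^k)+\int_C[kd/\alpha_p]\,d\chi . \]
The right hand side depends only on $k$, $d$, the graph and the characteristic
polynomial of $h$. So we may compute it for $f$. Then $Y$ is toric and $I$ is
monomial, and only the three fixed points of the torus contribute.
\end{proof}

Let $a$ be the order of $I$. After Weierstrass preparation and a Tschirnhaus
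transformation, $I$ contains an element of order $a$ of the form
\[ \varphi=z^a+c_{a-2}(x,y)z^{a-2}+\ldots+c_0(x,y). \]
As in Hironaka's theory of maximal contact, let $N$ be the minimum of the
numbers $\ord(c_i)/(1-i/a)$ over all elements $\sum c_i(x,y)z^i$ of $I$ and all
$i<a$. Then $a\le N<\infty$. After a general linear change of $x,y$ the minimum
is also attained on $H=\{x=0\}$. We put $J=I|_H\subseteq\C\{y,z\}$.

\begin{lemma}\label{orders}
$a\le kd/w_3$ and $N\le kd/w_2$.
\end{lemma}
\begin{proof}
Every exceptional divisor $D$ over $0$ has $\ord_DI\ge a$. So Lemma \ref{zeta}
gives the first inequality. For the second we may assume $N>a$. If
$a\ord_Dz<N$ then $\ord_DI=a\ord_Dz$, and otherwise $\ord_DI\ge N$. The same
is true for the monomial ideal $I'=(z^a)+\m^{N'}$ with an integer $N'\ge N$.
Hence $\zeta(I)$ and $\zeta(I')=[a]+2[N']$ have the same terms below $N$. Thus
only one of the three numbers $kd/w_i$ is smaller than $N$.
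\end{proof}

Next we bound the log discrepancies of the Rees valuations of $J$ from both
sides. Recall that a divisorial valuation is a Rees valuation of $J$ if and
only if the quotient of two suitable elements of $J$ of minimal value is not
constant on the divisor. The second inequality below is a weak form of the
inequality of Demailly and Pham \cite{DP} in dimension two.

\begin{lemma}\label{lower}
The ideal $J$ has Rees valuations $u_1,u_2$ with
\[ \frac{A(u_1)}{u_1(J)}\ge\frac1a+\frac1N,\qquad
   \frac{A(u_2)}{u_2(J)}\ge\frac1a+\frac a{e(J)} . \]
\end{lemma}
\begin{proof}
Suppose that an ideal $J'\subseteq\C\{\eta,\xi\}$ contains a Weierstrass
polynomial of degree $l$ in $\xi$. Then every divisorial valuation $u$ centred
at the origin satisfies
\begin{equation}\label{weier}
A(u)\ge u(\eta)+u(J')/l .
\end{equation}
Indeed, extracting a root of $\eta$ does not change $A(u)-u(\eta)$. So we may
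assume that the polynomial is a product of $l$ factors $\xi-\xi_i(\eta)$. Each
of them forms a coordinate system with $\eta$, and therefore
$A(u)\ge u(\eta)+u(\xi-\xi_i)$.

By the degree formula of Rees \cite{R} there are positive numbers $d_u$,
indexed by the Rees valuations of $J$, with $e(J)=\sum d_u\,u(J)$ and
$a=e(J|_{y=0})=\sum d_u\,u(y)$. So one of them has $u(y)/u(J)\ge a/e(J)$. By
(\ref{weier}) it can serve as $u_2$.

To find $u_1$ write $N/a=p/q$ and substitute $y=\eta^q$, $z=\eta^p\xi$. Then
$J=\eta^{pa}J'$, and every element of $J$, divided by $\eta^{pa}$, restricts on
$\eta=0$ to a polynomial in $\xi$. If these polynomials span a space of
dimension $\ge2$ then $\ord_\eta$ induces a Rees valuation of $J$. For it the
quotient in question is $(p+q)/pa=1/a+1/N$.

Otherwise all of them are constant multiples of the polynomial $P$ coming from
$\varphi$. This is monic of degree $a$ without a term $\xi^{a-1}$. It differs
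from $\xi^a$ because the minimum $N$ is attained on $H$. So $P$ has two
distinct roots, and one root $\xi_0$ has multiplicity $l\le a/2$. The point
$(0,\xi_0)$ is an isolated zero of $J'$. Let $u$ be a Rees valuation of $J'$ at
this point. Its restriction $u_1$ to $\C\{y,z\}$ is a Rees valuation of $J$.
As $dy\wedge dz=q\eta^{p+q-1}d\eta\wedge d\xi$, inequality (\ref{weier}) gives
\begin{align*}
A(u_1)&\ge(p+q)\,u(\eta)+\frac2a\,u(J')\\
 &\ge\Bigl(\frac1a+\frac1N\Bigr)\bigl(pa\,u(\eta)+u(J')\bigr)
 =\Bigl(\frac1a+\frac1N\Bigr)u_1(J).\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{upper}
Every Rees valuation $u$ of $J$ satisfies
\[ \frac{A(u)}{u(J)}\le\frac{A(v)-v(x)}{kd}. \]
\end{lemma}
\begin{proof}
On the normalized strict transform of $H$ in $Y$ the centre of $u$ is a curve
on which $\O(-kM)$ has positive degree. Hence its image in $Y$ meets $C$. In a
chart of Lemma \ref{chart} at a common point write $x=z_1^{rv(x)}x'$. The
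surface $\{x'=0\}$ is reduced. Up to a factor, $u$ is induced by the order
along a curve $D$ on its normalization. Put $s=\ord_Dz_1\ge1$. Then
$\ord_DJ=kms$.

The form $dy\wedge dz$ on $H$ is the residue of $dx\wedge dy\wedge dz/x$. Up to
a unit it is therefore $z_1^{A_0-1-rv(x)}$ times the residue of
$dz_1\wedge dz_2\wedge dz_3/x'$. The latter generates the dualizing sheaf of
$\{x'=0\}$. Its divisor on the normalization is minus the conductor, so its
order along $D$ is at most $0$. We obtain
\[ A(\ord_D)\le(A_0-1-rv(x))s+1\le(A_0-rv(x))s . \]
Now divide by $kms=kdrs$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Put $t_1=v(x)$, $t_3=kd/a$ and $t_2=w_1w_2w_3/t_1t_3$. By Lemma \ref{ideal} we
have $t_2=kd\cdot a/e(J)$. Lemmas \ref{lower} and \ref{upper} together with
(\ref{known}) give
\begin{equation}\label{two}
t_1+kd/N+t_3\le w_1+w_2+w_3,\qquad t_1+t_2+t_3\le w_1+w_2+w_3 .
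\end{equation}
By Lemma \ref{orders} we know $t_3\ge w_3$ and $kd/N\ge w_2$. So the first
inequality shows $t_1\le w_1$. Now $t_i-w_i\ge w_i\log(t_i/w_i)$, with equality
only for $t_i=w_i$. Since $t_1t_2t_3=w_1w_2w_3$, summation yields
\[ \sum(t_i-w_i)\ge(w_1-w_2)\log\frac{t_1}{w_1}
   +(w_3-w_2)\log\frac{t_3}{w_3}\ge0 . \]
The second inequality of (\ref{two}) forces $t_i=w_i$ for all $i$. The first
then gives $N=kd/w_2$. In particular $e(J)=aN$.

The ideal $J$ is contained in the integral closure of $(y^N,z^a)$ and has the
same multiplicity. By the theorem of Rees \cite[Theorem 11.3.1]{HS} the two
ideals have the same integral closure. Hence $y$ lies in the multiplier ideal
of $J^\kappa$ for $\kappa<2/N+1/a=(2w_2+w_3)/kd$.

We extend $y$ from $H$ as in the proof of the restriction theorem
\cite[9.5.1]{Laz}. Let $\sigma:W\to(\C^3,0)$ be a log resolution of $I$ and $H$
which dominates $Y$. Write $I\O_W=\O(-D)$ and $\sigma^*H=H'+D'$, where $H'$ is
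the strict transform. With relative canonical divisors we have the exact
sequence
\[ 0\to\O(K_W-\lfloor\kappa D\rfloor-\sigma^*H)
   \to\O(K_W-\lfloor\kappa D\rfloor-D')
   \to\O_{H'}(K_{H'}-\lfloor\kappa D\rfloor)\to0 . \]
By local vanishing \cite[9.4.1]{Laz} the first sheaf has no higher direct
images. So $y$ is the restriction of a section $y'$ of the middle sheaf, which
is a function on $(\C^3,0)$. The coefficient of $E_0$ shows
\[ v(y')>\kappa kd+v(x)-A(v)=\kappa kd-w_2-w_3 . \]
Taking $\kappa$ close to its bound we get $v(y')\ge w_2$. In the same way $z$
extends to a function $z'$ with $v(z')\ge w_3$.

Now $x,y',z'$ are coordinates and $v(x)+v(y')+v(z')\ge A(v)$. So $v$ is an lc
place of the normal crossing divisor $xy'z'=0$. Consequently it is the monomial
valuation with weights $w_1,w_2,w_3$. As $v(g)=d$ we have $g=g_d+$ terms of
higher degree. By Lemma \ref{ideal} the space $Y$ coincides near $C$ with the
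weighted blowing up. The charts of Lemma \ref{chart} are then its usual
orbifold charts, and the restriction of $z_2$ to $z_1=0$ is, up to a unit, the
restriction of $g_d$ to a slice of the $\C^*$-action. So $dg_d$ does not vanish
on $\{g_d=0\}-0$, and $g_d$ has an isolated critical point. Together with
Proposition \ref{rational} this proves the Theorem.
\end{proof}

\noindent{\it Remarks.}
(i) If $L$ is a rational homology sphere, the proof uses nothing about the
monodromy but the number $\mu$.

(ii) In general it uses the characteristic polynomial of $h$ and, in Lemma
\ref{linking} only, that $h$ is semisimple. We do not know whether
semisimplicity can be dropped from the hypothesis.

\section{Multiplicity and symmetries}
\begin{corollary}
Let $g$ be any reduced germ such that $(\C^3,\{g=0\})$ is homeomorphic to
$(\C^3,X_f)$. Then, in suitable coordinates, $g$ is joined to $f$ by a
$\mu$-constant family, and both germs have multiplicity $\lceil d/w_3\rceil$.
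\end{corollary}
\begin{proof}
A reduced hypersurface which has the embedded topological type of a hyperplane
at some point is smooth there \cite{AC1,Le}. So $g$ has an isolated critical
point and Theorem \ref{main} applies. The family was described in section 2.
Every monomial of weighted degree $\ge d$ has ordinary degree $\ge d/w_3$. As
$g_d$ is not singular along the axis of the third coordinate $x_3$, it contains
a monomial $x_3^jx_i$. This has ordinary degree $\lceil d/w_3\rceil$.
\end{proof}

Thus every invariant of $\mu$-constant families, for instance the spectrum or
the Milnor lattice with its monodromy group, is the same for all germs
satisfying condition (ii). The results of \cite{Mu} on weighted homogeneous
singularities carry over as follows.

\begin{corollary}
Suppose that $X$ satisfies {\rm(ii)} but is not weighted homogeneous, and let
$G$ be its maximal reductive automorphism group. Then the coordinates in
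{\rm(iii)} can be chosen such that $G$ acts linearly, commutes with $\C^*$ and
preserves $X_0=\{g_d=0\}$. The group $G/(G\cap\C^*)$ embeds into $\Aut C$ and
acts faithfully on $H_1(L,\Z)$.
\end{corollary}
\begin{proof}
Here $\ep>0$, and $G$ is finite \cite[section 2]{Mu}. It preserves the
filtration $\F_j$ defined by $C$, and $R=\gr\O_X$ is the coordinate ring of
$X_0$. Choose $G$-stable subspaces of the $\F_j$ which map isomorphically onto
the graded pieces of $R_+/R_+^2$. Their bases give the required coordinates.
The surfaces $t^{-1}\cdot X$, $t\in\C^*$, form a $G$-invariant family with limit
$X_0$. Hence the links of $X$ and $X_0$ are equivariantly diffeomorphic. Now
apply \cite[Theorems 2 and 6]{Mu} to the reductive group $G\cdot\C^*$ of
automorphisms of $X_0$.
\end{proof}

\noindent{\it Example 1.} The link alone is not enough. It is well known that
$x^2+y^7+z^{14}$ and $x^3+y^4+z^{12}$ are both resolved by a single curve of
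genus $3$ and self intersection number $-1$. Their multiplicities differ.

\medskip\noindent{\it Example 2.} Nor is the characteristic polynomial alone
enough. Consider
\[ f=x^4+y^3z+z^{88},\qquad g=(yz-x^2)^2-xy^3+z^{88}. \]
Here $f$ has degree $88$ for the weights $22,29,1$ of $x,y,z$. The tangent
cones are rational quartics with a single cusp, of type $E_6$ and $A_6$,
respectively. Blow up the origin and then the cusp, with weights $(21,28,1)$ in
the first case and $(42,12,1)$ in the second. Both germs turn out to have the
zeta function $[4]+6[88]$. But $g$ does not satisfy (iii). For a quartic form of
weighted order $\ge88$ is at most linear in the variable of weight $1$. So it
defines a curve with a point of multiplicity at least three, whereas the
quartic belonging to $g$ has only a double point.

\end{document}
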